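\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\om}{\omega}
\newcommand{\sub}{\subseteq}
\newcommand{\pow}{\mathcal{P}}
\newcommand{\her}{\mathcal{H}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\rg}{\mathrm{rg}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Refl}{\mathrm{Refl}}
\newcommand{\rest}{\!\upharpoonright\!}
\newcommand{\com}{\circ}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\baire}{{}^{\om}\lambda}

\swapnumbers
\newtheorem{tm}{Theorem}[section]
\newtheorem{lem}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[tm]{Definition}

\title{Higher level definability at singular cardinals\\ under Martin's Maximum}
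\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\lambda$ be a singular strong limit cardinal of cofinality $\om$. We show that under Martin's Maximum, every subset of $\pow(\lambda)$ of cardinality $>\lambda$ which is definable from parameters over $\her_{\lambda^+}$ has a simply perfect subset, and no wellorder of $\pow(\lambda)$ is so definable. This extends to all sets in $L_{\lambda^+}(\her_{\lambda^+})$, and it applies to $\aleph_\om$ whenever $\aleph_\om$ is a strong limit. If $\lambda<\aleph_\lambda$, then there is no such wellorder of any subset of $\pow(\lambda)$ of cardinality $>\lambda$, and every $\Sigma_1(\her_{\lambda^+})$ subset of $\pow(\lambda)$ has the full $\lambda$-perfect set property. The same conclusions hold if some cardinal below $\lambda$ is $\om_1$-strongly compact. The proofs rest on a reflection principle, from which we build Cantor sets of elementary embeddings.
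\end{abstract}

\section{Introduction}\label{sec:intro}

Throughout, $\lambda$ is a singular strong limit cardinal of cofinality $\om$. The subsets of $\pow(\lambda)$ which are definable from parameters over $\her_{\lambda^+}$ are the $\lambda$-projective sets of Dimonte and Motto Ros \cite{DMR}. One would like axioms which do for these sets what large cardinals do for the projective sets of reals. We consider two tests:
\begin{enumerate}
\item[--] whether a definable set of cardinality $>\lambda$ must have a perfect subset, and
\item[--] whether a wellorder of $\pow(\lambda)$, or of a subset of cardinality $>\lambda$, can be definable.
\end{enumerate}
ZFC does not suffice. There are $\lambda$-projective wellorders of $\pow(\lambda)$ in $L$ and in short extender mice (see \cite[Remark 5.5]{Schl}), and Friedman and Honzik \cite{FH} forced one at $\aleph_\om$. Barrera, Dimonte and M\"uller \cite{BDM} give large cardinal lower bounds for the perfect set property already at the coanalytic level.

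On the positive side, suppose $\lambda$ is a limit of measurables. Extending work of L\"ucke and M\"uller \cite{LM}, Schlutzenberg \cite[Theorem 3.3]{Schl} settled both tests for $\Sigma_1(V_\lambda\cup\OR)$ sets. To admit the one further parameter $V_\lambda$, he assumed $I_2(\lambda)$. He then obtained simply perfect subsets, that is, copies of the Cantor space, and excluded long wellorders \cite[Theorem 3.11]{Schl}. Dimonte, Iannella and L\"ucke \cite{DIL} proved a related perfect set theorem from $I_2(\lambda)$, and showed that this axiom does not handle all parameters in $V_{\lambda+1}$. Under $I_0(\lambda)$, Cramer \cite{Cr} proved the $\lambda$-perfect set property for all sets in $L(V_{\lambda+1})$. Models with the same property have been built by Prikry-type forcing by Dimonte, Poveda and Thei \cite{DPT}, and at $\aleph_\om$ by Poveda and Thei \cite{PT}.

In these works, the outright implications which allow arbitrary parameters or more quantifiers need a rank-to-rank axiom at $\lambda$ itself, so they say nothing about $\aleph_\om$. We show that Martin's Maximum (MM) decides the matter at every $\lambda$ at once. Call a set \emph{definable} iff it belongs to $L_{\lambda^+}(\her_{\lambda^+})$. This includes all $\lambda$-projective sets.

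\begin{tm}\label{tm:main}
Let $\lambda$ be a singular strong limit cardinal of cofinality $\om$. Assume either that MM holds, or that there is an $\om_1$-strongly compact cardinal below $\lambda$. Then:
\begin{enumerate}
\item\label{item:cantor} Every definable $D\sub\pow(\lambda)$ of cardinality $>\lambda$ has a simply perfect subset.
\item\label{item:wo} No wellorder of $\pow(\lambda)$ is definable.
\end{enumerate}
If also $\lambda<\aleph_\lambda$, then:
\begin{enumerate}
\setcounter{enumi}{2}
\item\label{item:long} No wellorder of a set $D\sub\pow(\lambda)$ of cardinality $>\lambda$ is definable.
\item\label{item:psp} Every $\Sigma_1(\her_{\lambda^+})$ subset of $\pow(\lambda)$ has the $\lambda$-perfect set property.
\end{enumerate}
\end{tm}

So under MM, if $\aleph_\om$ is a strong limit, then no wellorder of $\pow(\aleph_\om)$ is definable over $\her_{\aleph_{\om+1}}$, from any parameters. The situation at $\om_1$ is the opposite: MM gives a wellorder of $\pow(\om_1)$ which is definable from a parameter over $\her_{\om_2}$ (see Caicedo and Veli\v{c}kovi\'c \cite{CV}). Countable cofinality also matters, since Shelah \cite{Sh} showed that $L(\pow(\kappa))$ satisfies choice for singular strong limit $\kappa$ of uncountable cofinality. Theorem~\ref{tm:main} does not reach all of $L(\pow(\lambda))$, and unlike the results of \cite{Schl}, it does not allow ordinal parameters above $\lambda^+$.

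In \S\ref{sec:refl} we isolate a reflection principle $\Refl(\lambda)$ and derive it from each of the two hypotheses. In \S\ref{sec:perfect}, the main part of the paper, we deduce part~\ref{item:cantor} from $\Refl(\lambda)$. The arguments of \cite{LM} and \cite{Schl} move a member of $D$ by iteration maps. These maps move most parameters, and they are unavailable at $\aleph_\om$. We instead move a member of $D$ by limits of elementary embeddings of a small structure. Such a limit need not be elementary. However, we build infinitely many limits together, in such a way that each one certifies the previous one. In \S\ref{sec:wo} we obtain the other parts of the theorem, using some pcf theory. We end with questions in \S\ref{sec:questions}.

Several ingredients come from earlier work. Lemma~\ref{lem:MM} adapts the argument by which stationary reflection refutes Shelah's principle $\mathrm{ADS}_\lambda$ (see \cite{CFM}). Lemma~\ref{lem:sandwich} is a form of Keisler's sandwich argument \cite{Kei}. Limits of elementary embeddings are used under rank-to-rank axioms by Laver \cite{La} and Cramer \cite{Cr}. Lemma~\ref{lem:cofinal} uses Shelah's method of characteristic functions of hulls (see \cite{AM}).

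\subsection{Notation}

We work in ZFC. Fix a strictly increasing sequence $\langle\lambda_n\rangle_{n<\om}$ of regular cardinals cofinal in $\lambda$. Fix also a bijection $e$ from $\lambda$ onto the set of bounded subsets of $\lambda$.

We give $\baire$ the product of the discrete topologies. We give $\pow(\lambda)$ the bounded topology, in which the basic neighbourhoods of $x$ are the sets $\{y\mid y\cap\lambda_n=x\cap\lambda_n\}$. The map $x\mapsto\langle e^{-1}(x\cap\lambda_n)\rangle_{n<\om}$ is a definable homeomorphism of $\pow(\lambda)$ onto a subset of $\baire$. So we may work with $\baire$ when convenient.

A set \emph{has a simply perfect subset} iff it contains the range of a continuous injection with domain ${}^\om2$. This agrees with \cite[Definition 3.10]{Schl}. A set has the \emph{$\lambda$-perfect set property} iff it has cardinality $\leq\lambda$ or contains a closed homeomorphic copy of $\pow(\lambda)$.

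For $\om$-sequences of ordinals, $<^*$, $\leq^*$ and $=^*$ denote comparison modulo finite sets. Note that a subset of $\her_{\lambda^+}$ is definable if it is first order definable from parameters over $\her_{\lambda^+}$ together with finitely many definable predicates.

\section{Reflection of Unpredictability}\label{sec:refl}

\begin{dfn}
A \emph{predictor} is a function $F$ with domain ${}^{<\om}\lambda$ whose values are countable sets. Let $R$ be any set and $\Gamma\sub\baire\times R$. We say that $F$ \emph{predicts} $\Gamma$ iff for each $(z,v)\in\Gamma$ there is $n<\om$ with $v\in F(z\rest n)$. If there is such an $F$, then $\Gamma$ is \emph{predictable}.

The principle $\Refl(\lambda,\mu)$ says that every unpredictable set has an unpredictable subset of cardinality $\leq\mu$. The principle $\Refl(\lambda)$ says that $\Refl(\lambda,\mu)$ holds for some $\mu<\lambda$.
\end{dfn}

The next lemma uses only the following consequence of MM, known as RP (see \cite{FMS} and \cite[Chapter 37]{Jech}). If $\theta\geq\om_2$ is regular and $S\sub[\her_\theta]^\om$ is stationary, then there is a continuous $\in$-chain $\langle N_\xi\rangle_{\xi<\om_1}$ of countable elementary substructures of $\her_\theta$ such that $N_\xi\in S$ for stationarily many $\xi$.

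\begin{lem}\label{lem:MM}
MM implies $\Refl(\lambda,\om_1)$.
\end{lem}
\begin{proof}
Let $\Gamma\sub\baire\times R$ be unpredictable and let $\theta$ be a sufficiently large regular cardinal. Let $S$ be the set of countable $N\preceq\her_\theta$ such that $\Gamma\in N$ and there is $(z,v)\in\Gamma$ with $\rg(z)\sub N$ and $v\notin N$.

Then $S$ is stationary. Otherwise there is a Skolemized expansion of $(\her_\theta,\in,\Gamma)$, in a countable language with a constant for $\Gamma$, having no elementary substructure in $S$. Let $F(s)$ be the Skolem hull of $\rg(s)$ in this expansion. For $(z,v)\in\Gamma$, the hull $\bigcup_nF(z\rest n)$ is not in $S$, so it contains $v$. So $F$ predicts $\Gamma$, a contradiction.

Let $\langle N_\xi\rangle_{\xi<\om_1}$ be given by RP, and let $E$ be the stationary set of limit ordinals $\xi$ with $N_\xi\in S$. For $\xi\in E$, by elementarity we can choose $(z_\xi,v_\xi)\in N_{\xi+1}$ witnessing that $N_\xi\in S$. Since $v_\xi\in N_{\xi+1}\setminus N_\xi$, the $v_\xi$ are pairwise distinct.

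Suppose $F$ predicts $\{(z_\xi,v_\xi)\mid\xi\in E\}$. Choose a finite initial segment $s_\xi$ of $z_\xi$ with $v_\xi\in F(s_\xi)$. As $s_\xi\in N_\xi$, pressing down gives a single $s$ with $s_\xi=s$ for uncountably many $\xi$. But then $F(s)$ is uncountable.
\end{proof}

Recall that if $\delta$ is $\om_1$-strongly compact, then for every set $X$ there is a countably complete fine ultrafilter over $\pow_\delta(X)$; see \cite{BM}.

\begin{lem}\label{lem:sc}
If $\delta<\lambda$ is $\om_1$-strongly compact, then $\Refl(\lambda,\delta)$ holds.
\end{lem}
\begin{proof}
Suppose each $Q\in\pow_\delta(\Gamma)$ is predicted by some $F_Q$, and fix an enumeration of each countable set $F_Q(s)$. Let $U$ be a countably complete fine ultrafilter over $\pow_\delta(\Gamma)$. For each $w=(z,v)\in\Gamma$ there are $n_w,k_w<\om$ such that for $U$-almost all $Q$, $v$ is the $k_w$th element of $F_Q(z\rest n_w)$. Any two members of $U$ meet, so $v$ is determined by the pair $(z\rest n_w,k_w)$. Hence
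\[F(s)=\{v\mid\text{there is }w=(z,v)\in\Gamma\text{ with }z\rest n_w=s\}\]
is countable for each $s$, and $F$ predicts $\Gamma$.
\end{proof}

\section{Simply Perfect Subsets}\label{sec:perfect}

In this section we prove the following. With Lemmas~\ref{lem:MM} and~\ref{lem:sc}, it gives part~\ref{item:cantor} of Theorem~\ref{tm:main}.

\begin{tm}\label{tm:cantor}
Assume $\Refl(\lambda)$. Then every definable $A\sub\baire$ of cardinality $>\lambda$ has a simply perfect subset.
\end{tm}

Fix such a set $A$. Fix an infinite $\mu<\lambda$ such that $\Refl(\lambda,\mu)$ holds. Increasing $\mu$ if necessary, we may assume $\mu^\om=\mu$.

\subsection{Charts}

We first put the definition of $A$ in a convenient form. Suppose $\Bb$ is a structure with universe $\lambda$ which includes the relation $<$ and constants for all ordinals $\leq\om$. Let $\Bb^*$ be its expansion by a second sort $\baire$ and the \emph{evaluation map}. This map sends $(x,\alpha)$ to $x(\alpha)$ if $\alpha<\om$, and to $0$ otherwise.

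\begin{lem}\label{lem:normal}
There are such a structure $\Bb$ and a set $T\sub\lambda\times\baire$ such that:
\begin{enumerate}
\item The language of $\Bb$ consists of countably many relations and constants. These include a wellorder $W$ of $\lambda$ and a constant for each $\lambda_n$.
\item\label{item:rec} There is a formula $\varphi$ such that for all $a,x$,
\[T(a,x)\iff(\Bb^*,T\rest a)\models\varphi(a,x),\]
where $T\rest a=\{(b,y)\in T\mid b\text{ strictly precedes }a\text{ in }W\}$.
\item The set $A$ is first order definable without parameters in $(\Bb^*,T)$.
\end{enumerate}
\end{lem}
\begin{proof}
This is the usual presentation of the constructible hierarchy by iterated truth predicates. Put into $\Bb$ the graph of a pairing function and the relation ``$\alpha\in e(\beta)$''. Let $x\in\baire$ code the set $\bigcup_ne(x(n))$. Every subset of $\lambda$ has a code, and wellfoundedness of a coded relation can be expressed by quantifying over $\baire$. So $\Bb^*$ interprets $\her_{\lambda^+}$.

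Fix $\alpha\in[\lambda,\lambda^+)$ with $A\in L_\alpha(\her_{\lambda^+})$, and let $W$ have ordertype $\om\cdot(\alpha+1)$. Each element of $L_\alpha(\her_{\lambda^+})$ has a name, which is a finite tree labelled by formulas, ordinals $<\alpha$ and codes for elements of $\her_{\lambda^+}$. Using $W$, we code finite tuples of names by elements of $\baire$.

For $a$ of $W$-rank $\om\cdot\beta+k$, let $T(a,x)$ say that $x$ codes a formula of complexity $\leq k$ and a tuple of names satisfying it in $L_\beta(\her_{\lambda^+})$. Atomic statements about names reduce to truth at lower levels, or in $\her_{\lambda^+}$. Together with Tarski's clauses, this gives (\ref{item:rec}). Finally, add to $\Bb$ the graph of a code for a name for $A$.
\end{proof}

If $A$ is $\lambda$-projective, one can omit $T$ and $W$ in all that follows. Let $\Aa=(\Bb^*,T)$.

\begin{dfn}
A set $Y\sub\lambda$ is \emph{closed} iff $(Y,{}^\om Y)$ is the universe of an elementary substructure of $\Aa$. A \emph{chart} is an injection $p:\mu\to\lambda$ with closed range.

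The \emph{shape} of a chart $p$ is the structure $\Ss$ with universe $(\mu,{}^\om\mu)$ for which the maps $\xi\mapsto p(\xi)$ and $x\mapsto p\com x$ form an elementary embedding $\Ss\to\Aa$. The \emph{base} of $\Ss$ is its reduct to the first sort and the language of $\Bb$.

For any $p:\mu\to\lambda$, write $p[n]=p\cap(\mu\times\lambda_n)$.
\end{dfn}

Since $\mu^\om=\mu$, closing off in $\om_1$ steps shows that every subset of $\lambda$ of cardinality $\leq\mu$ is contained in the range of a chart. There are at most $2^\mu<\lambda$ shapes. For each $n$ there are fewer than $\lambda$ possible values of $p[n]$. If charts $p,q$ have the same shape, then $p(\xi)<\lambda_n$ iff $q(\xi)<\lambda_n$.

We always extend maps on the first sort to the second sort by composition. An embedding of bases then respects the evaluation map, but it need not respect $T$, nor be elementary.

\begin{lem}\label{lem:sandwich}
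For $j<\om$, let $\Ss_j$ be a shape and let $h_j$ embed the base of $\Ss_j$ into the base of $\Ss_{j+1}$. Suppose that each $h_{j+1}\com h_j:\Ss_j\to\Ss_{j+2}$ is elementary, and that $W$ is wellfounded in the direct limit of the bases. Then $h_0:\Ss_0\to\Ss_1$ is elementary.
\end{lem}
\begin{proof}
Drop the predicate $T$ from each $\Ss_j$, and let $\Cc$ be the two-sorted direct limit under the maps $h_j$. The shapes with even index form an elementary chain, with direct limit of the form $(\Cc,T_{\rm even})$. Those with odd index likewise give $(\Cc,T_{\rm odd})$.

Both structures satisfy the first order sentence expressing Lemma~\ref{lem:normal}(\ref{item:rec}). By induction along the wellfounded relation $W^\Cc$, we get $T_{\rm even}=T_{\rm odd}$. So $\Ss_0$ and $\Ss_1$ embed elementarily in the same structure, and these embeddings commute with $h_0$.
\end{proof}

\subsection{Nontrivial Problems}

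A \emph{problem} is a pair $(Z,f)$, where $Z$ is a set of charts of one shape and $f$ is a function with domain $Z$. We will attach labels to charts, and call a problem trivial when $f(q)$ can be predicted from $q$ and its label. The label of $p$ will itself consist of predictors, for problems which ask where $p$ sits inside a larger chart.

\begin{dfn}
An \emph{index} is a pair $i=(\Ss,g)$, where $\Ss$ is a shape and $g$ is a function into $\mu$ whose domain is a subset of ${}^\mu\mu$ of cardinality $\leq\mu$. Let $I$ be the set of indices, so $|I|\leq2^\mu$.

For a chart $p$ and an index $i=(\Ss,g)$, define the problem $(Z_{p,i},f_{p,i})$ by
\begin{gather*}
Z_{p,i}=\{q\mid q\text{ is a chart of shape }\Ss,\ \rg(p)\sub\rg(q)\text{ and }q^{-1}\com p\in\dom(g)\},\\
f_{p,i}(q)=g(q^{-1}\com p).
\end{gather*}
A \emph{label} is a function $\tau$ on $I$ such that each $\tau(i)$ is a predictor whose values are subsets of $\mu$. A \emph{partial label} is the restriction of a label to a subset of $I$. For a label $\tau$, let
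\[\tau[n]=\big\langle\tau(i)\rest{}^{\leq n}\lambda_n\big\rangle_{i\in I}.\]
\end{dfn}

Because $\lambda$ is a strong limit, there are at most $\lambda$ triples of the form $(n,q[n],\tau[n])$. Fix an injection $\#$ of the set of these triples into $\lambda$. For a chart $q$ and a label $\tau$, put
\[z(q,\tau)=\big\langle\#(n,q[n],\tau[n])\big\rangle_{n<\om}\in\baire.\]

An \emph{assignment} is a function $t$ which gives each chart $q$ a partial label $t(q)$. For a problem $(Z,f)$, let
\[\Gamma_t(Z,f)=\big\{\big(z(q,\tau),f(q)\big)\ \big|\ q\in Z\text{ and }\tau\text{ is a label extending }t(q)\big\}.\]
Say that $t$ is \emph{sound} iff for all charts $p$ and all $i\in\dom(t(p))$, the predictor $t(p)(i)$ predicts $\Gamma_t(Z_{p,i},f_{p,i})$.

Order the assignments by pointwise inclusion. Extending $t$ can only shrink the sets $\Gamma_t(Z,f)$; this is the reason for using all labels extending $t(q)$. So the union of a chain of sound assignments is sound. The empty assignment is sound too. By Zorn's lemma, \emph{fix a maximal sound assignment $t$}.

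\begin{dfn}
A problem $(Z,f)$ is \emph{trivial} iff $\Gamma_t(Z,f)$ is predictable.
\end{dfn}

Composing $f$ with an injection does not affect triviality. A predictor names at most $\lambda$ values, so if $f$ takes more than $\lambda$ values, then $(Z,f)$ is nontrivial. We also have:
\begin{equation}\label{eqn:max}
\text{If }(Z_{p,i},f_{p,i})\text{ is trivial, then }i\in\dom(t(p)).
\end{equation}
For otherwise, take a predictor for $\Gamma_t(Z_{p,i},f_{p,i})$ whose values are subsets of $\mu$. Adding it to $t(p)$ at the index $i$ gives a larger sound assignment.

For $q\in Z$, write $Z\langle q,n\rangle=\{q'\in Z\mid q'[n]=q[n]\}$. We keep the name $f$ for restrictions of $f$.

\begin{lem}[Splitting]\label{lem:split}
Let $(Z,f)$ be nontrivial. Then there are $q_0,q_1\in Z$ such that $f(q_0)\neq f(q_1)$, and $(Z\langle q_0,n\rangle,f)$ and $(Z\langle q_1,n\rangle,f)$ are nontrivial for all $n<\om$.
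\end{lem}
\begin{proof}
Let $Z^*$ be the set of $q\in Z$ such that $(Z\langle q,n\rangle,f)$ is nontrivial for all $n$. Suppose that $f$ takes at most one value on $Z^*$. For each pair $(n,q[n])$ such that $q\in Z$ and $(Z\langle q,n\rangle,f)$ is trivial, fix a predictor $F_{n,q[n]}$ witnessing this.

For $s\in{}^{<\om}\lambda$, let $F(s)$ be the union of $f``Z^*$ with all sets $F_{n,a}(s\rest l)$ such that $n<|s|$, $l\leq|s|$, $s(n)$ has the form $\#(n,a,\cdot)$, and $F_{n,a}$ is defined. Then $F$ predicts $\Gamma_t(Z,f)$, a contradiction.
\end{proof}

The next lemma is the only use of reflection in the proof.

\begin{lem}[Lifting]\label{lem:lift}
Let $(Z,f)$ be nontrivial. Then there are $p\in Z$, a chart $r$, and a set $Z'$ of charts having the shape of $r$, such that:
\begin{enumerate}
\item For each $q\in Z'$, we have $\rg(p)\sub\rg(q)$, and $\Phi(q)=r\com q^{-1}\com p$ belongs to $Z$.
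\item The problem $(Z',f\com\Phi)$ is nontrivial.
\end{enumerate}
\end{lem}
\begin{proof}
By $\Refl(\lambda,\mu)$, there is a set $Q^*$ of at most $\mu$ pairs $(p,\tau)$, with $p\in Z$ and $\tau$ a label extending $t(p)$, such that
\[\Gamma^*=\big\{\big(z(p,\tau),f(p)\big)\ \big|\ (p,\tau)\in Q^*\big\}\]
is unpredictable. Let $Q$ be the set of charts occurring in $Q^*$. Choose a chart $r$ with $\rg(p)\sub\rg(r)$ for all $p\in Q$, and an injection $\iota:f``Q\to\mu$. Let $i=(\Ss,g)$, where $\Ss$ is the shape of $r$ and
\[\dom(g)=\{r^{-1}\com p\mid p\in Q\},\qquad g(r^{-1}\com p)=\iota(f(p)).\]

If $p\in Q$ and $q\in Z_{p,i}$, then $r\com q^{-1}\com p\in Q$ and $f_{p,i}(q)=\iota(f(r\com q^{-1}\com p))$. So it suffices to find $p\in Q$ such that $(Z_{p,i},f_{p,i})$ is nontrivial, and then take $Z'=Z_{p,i}$.

Suppose there is no such $p$. Fix a label $\sigma$ extending $t(r)$, and let $z^*=z(r,\sigma)$. Let $(p,\tau)\in Q^*$. By (\ref{eqn:max}), $t(p)(i)$ is defined. So it equals $\tau(i)$, and by soundness it predicts $\Gamma_t(Z_{p,i},f_{p,i})$. Now $r\in Z_{p,i}$ and $f_{p,i}(r)=\iota(f(p))$. Hence
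\begin{equation}\label{eqn:guess}
\iota(f(p))\in\tau(i)(z^*\rest n)\quad\text{for some }n<\om.
\end{equation}

Neither $i$ nor $z^*$ depends on $(p,\tau)$, so we can define a predictor $F$ as follows. If $s$ has length $m+1$ and $s(m)$ has the form $\#(m,\cdot,\tau[m])$, let
\[F(s)=\iota^{-1}\Big[\bigcup\big\{\tau(i)(z^*\rest n)\ \big|\ z^*\rest n\in{}^{\leq m}\lambda_m\big\}\Big].\]
This set is countable and depends only on $\tau[m]$. For other $s$, let $F(s)=\emptyset$. Each $z^*\rest n$ lies in ${}^{\leq m}\lambda_m$ for all large $m$. So by (\ref{eqn:guess}), $F$ predicts $\Gamma^*$, a contradiction.
\end{proof}

In the notation of the lemma, $q$ and $r$ have the same shape. Therefore
\begin{equation}\label{eqn:lip}
\Phi(q)[n]=r\com(q[n])^{-1}\com p[n],
\end{equation}
and in particular $\Phi(q)[n]$ depends only on $q[n]$.

\subsection{The Cantor Set}

\begin{proof}[Proof of Theorem~\ref{tm:cantor}]
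For each $x\in A$, choose a chart $p_x$ with $\rg(x)\sub\rg(p_x)$. There are fewer than $\lambda$ possibilities for the shape of $p_x$ and the sequence $p_x^{-1}\com x$. So more than $\lambda$ many $x$ give the same shape $\Ss_0$ and the same sequence $\bar x\in{}^\om\mu$. Let $Z_\emptyset$ be the set of the corresponding charts, and let $f_\emptyset(p)=p\com\bar x$. Then $f_\emptyset$ takes more than $\lambda$ values, all in $A$. So $(Z_\emptyset,f_\emptyset)$ is nontrivial.

We define nontrivial problems $(Z_s,f_s)$ for $s\in{}^{<\om}2$. Each $f_s$ will be the composite of $f_\emptyset$ with finitely many maps of the form $\Phi$. So by (\ref{eqn:lip}), for each $l$ there is $n$ such that $f_s(q)(l)$ depends only on $q[n]$.

Given $(Z_s,f_s)$, apply Lemma~\ref{lem:lift} to obtain $p_s\in Z_s$, $r_s$, $Z'$ and $\Phi_s:Z'\to Z_s$. Put $f'=f_s\com\Phi_s$. Apply Lemma~\ref{lem:split} to $(Z',f')$ to obtain $q_0,q_1$, and fix $l$ with $f'(q_0)(l)\neq f'(q_1)(l)$. Take $n>|s|$ so large that $f'(q)(l)$ depends only on $q[n]$. For $d<2$, let
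\[Z_{s^\frown d}=Z'\langle q_d,n\rangle,\qquad f_{s^\frown d}=f'\rest Z_{s^\frown d}.\]
Thus, when $s\neq\emptyset$, all $q\in Z_s$ have the same value of $q[|s|]$.

Now fix $c\in{}^\om2$. Write $Z_j,p_j,r_j,\Phi_j$ for the objects attached to $c\rest j$. Let $\Ss_j$ be the shape of the members of $Z_j$. So $p_j$ has shape $\Ss_j$ and $r_j$ has shape $\Ss_{j+1}$. For $m>j$, let
\[Z_{j,m}=(\Phi_j\com\cdots\com\Phi_{m-1})``Z_m\sub Z_j.\]
These sets are nonempty and decrease with $m$. By (\ref{eqn:lip}), all $q\in Z_{j,m}$ have the same value of $q[m]$. Let $k_j:\mu\to\lambda$ be the union of these values over $m>j$. On each finite set, $k_j$ agrees with a chart of shape $\Ss_j$. So $k_j$ embeds the base of $\Ss_j$ into $\Bb$.

Passing to the limit in (\ref{eqn:lip}), we get
\begin{equation}\label{eqn:limit}
\rg(p_j)\sub\rg(k_{j+1})\quad\text{and}\quad k_j=r_j\com k_{j+1}^{-1}\com p_j.
\end{equation}
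Also, since $p_{j+1}\in Z_{j+1}$,
\begin{equation}\label{eqn:agree}
k_{j+1}[j+1]=p_{j+1}[j+1].
\end{equation}

We claim that $k_0:\Ss_0\to\Aa$ is elementary. Let
\[h_j=k_{j+1}^{-1}\com p_j=r_j^{-1}\com k_j.\]
This map embeds the base of $\Ss_j$ into the base of $\Ss_{j+1}$. We verify the two hypotheses of Lemma~\ref{lem:sandwich}. First,
\[h_{j+1}\com h_j=(r_{j+1}^{-1}\com k_{j+1})\com(k_{j+1}^{-1}\com p_j)=r_{j+1}^{-1}\com p_j.\]
This is elementary, because $p_j$ and $r_{j+1}$ are charts and $\rg(p_j)\sub\rg(r_{j+1})$ by (\ref{eqn:limit}).

Second, suppose $p_j(\xi)<\lambda_{j+1}$. Since $k_{j+1}(h_j(\xi))=p_j(\xi)$, line (\ref{eqn:agree}) gives
\[p_{j+1}(h_j(\xi))=p_j(\xi).\]
Consider an element of the direct limit of the bases, represented by $\xi_j$ in $\Ss_j$ for all large $j$. The maps $h_j$ preserve $<$ and the constants $\lambda_n$, so there is one $n$ such that $p_j(\xi_j)<\lambda_n$ for all these $j$. Hence $p_j(\xi_j)$ is eventually constant. The eventual values define an embedding of the direct limit of the bases into $\Bb$. So $W$ is wellfounded in that limit.

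By Lemma~\ref{lem:sandwich}, $h_0$ is elementary. Hence so is $k_0=r_0\com h_0$, as claimed.

Let $y_c=k_0\com\bar x$. We have $p_0\com\bar x\in A$, both $p_0$ and $k_0$ are elementary, and $A$ is first order definable in $\Aa$. Therefore $y_c\in A$.

The map $c\mapsto y_c$ is continuous, since $k_0[m]$ depends only on $c\rest m$ for $m>0$. To see that it is injective, suppose $c$ and $c'$ split at $s$, with $c(|s|)=0$. Let $q_0,q_1,l$ be as chosen at $s$. Then $y_c(l)=f'(q_0)(l)$ and $y_{c'}(l)=f'(q_1)(l)$, and these differ.
\end{proof}

\section{Wellorders and the Perfect Set Property}\label{sec:wo}

\subsection{Wellorders of the Power Set}

A wellorderable set can have a simply perfect subset. So to refute a definable wellorder, we use it to define a set of the following kind.

\begin{lem}\label{lem:thin}
If $\leq^*$ prewellorders $G\sub\baire$, then $G$ has no simply perfect subset.
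\end{lem}
\begin{proof}
Suppose $K\sub G$ is a copy of ${}^\om2$. By compactness, the members of $K$ take only countably many values in total. So each $=^*$-class meets $K$ in a countable set. The strict part of $\leq^*$ on $K$ is a wellfounded Borel relation in the classical sense. Hence it has countable rank \cite[Theorem 31.1]{Kec}. So $K$ meets only countably many $=^*$-classes, and $K$ is countable, a contradiction.
\end{proof}

\begin{tm}\label{tm:wo}
Assume $\Refl(\lambda)$. Then no wellorder of $\pow(\lambda)$ is definable.
\end{tm}
\begin{proof}
Otherwise there is a definable wellorder of $\baire$. Any $\lambda$ members of $\prod_n\lambda_n$ have a strict upper bound modulo finite sets. For $\alpha<\lambda^+$, let $g_\alpha$ be the first member of $\prod_n\lambda_n$, in the wellorder, such that $g_\beta<^*g_\alpha$ for all $\beta<\alpha$. Each proper initial segment of this sequence lies in $\her_{\lambda^+}$, so $\{g_\alpha\mid\alpha<\lambda^+\}$ is definable. This contradicts Theorem~\ref{tm:cantor} and Lemma~\ref{lem:thin}.
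\end{proof}

This gives part~\ref{item:wo} of Theorem~\ref{tm:main}.

\subsection{Below the Fixed Points}

For the rest of this section, assume $\Refl(\lambda)$, $\lambda<\aleph_\lambda$ and $2^\lambda=\lambda^+$. The last equation follows from either hypothesis of Theorem~\ref{tm:main}. Indeed, the singular cardinal hypothesis holds under MM \cite{FMS}, and it holds above an $\om_1$-strongly compact cardinal \cite{BM}.

\begin{lem}\label{lem:cofinal}
Let $D\sub\baire$ have cardinality $>\lambda$. Then there are a set $b$ of regular cardinals, cofinal in $\lambda$ and of ordertype $\om$, and a definable map $\chi:\baire\to\prod b$, such that $\chi``D$ is $<^*$-cofinal in $\prod b$.
\end{lem}
\begin{proof}
Since $\lambda<\aleph_\lambda$, there is an uncountable $\nu<\lambda$ such that the set $R$ of regular cardinals in $(\nu,\lambda)$ has cardinality $\leq\nu$. For $0<\gamma<\lambda$, fix an increasing cofinal map $c_\gamma:\cof(\gamma)\to\gamma$, where successor ordinals have cofinality $1$.

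For $Y\sub\lambda$, let $\Cl(Y)$ be the closure of $Y\cup R\cup\nu$ under the two partial operations
\[(\gamma,\xi)\mapsto c_\gamma(\xi),\qquad(\gamma,\beta)\mapsto\min\{\xi\mid c_\gamma(\xi)\geq\beta\}.\]
For $|Y|\leq\nu$ and $x\in\baire$, define $\chi_{Y,x}\in\prod R$ by
\[\chi_{Y,x}(\theta)=\sup\big(\Cl(Y\cup\rg(x))\cap\theta\big).\]
Order $\prod R$ by eventual strict domination.

We claim that for some $Y$ of cardinality $\leq\nu$, the set $\{\chi_{Y,x}\mid x\in D\}$ is unbounded. Suppose not. Build an increasing sequence $\langle Y_i\rangle_{i<\om_1}$ of sets of cardinality $\leq\nu$, and functions $g_i\in\prod R$, such that $g_i$ bounds $\{\chi_{Y_i,x}\mid x\in D\}$ and $\rg(g_i)\sub Y_{i+1}$. Let $Y=\bigcup_iY_i$.

Fix $x\in D$. There is $n$ with $\lambda_n\geq\nu$ such that for unboundedly many $i$, we have $\chi_{Y_i,x}(\theta)<g_i(\theta)$ for all $\theta\in R$ above $\lambda_n$. Let
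\[N=\Cl(Y\cup\rg(x)),\qquad M=N\cap\Cl(Y\cup\lambda_n).\]
We show that $M=N$. Suppose $\beta\in N\setminus M$. Let $\gamma$ be the least member of $M$ above $\beta$, and let $\theta=\cof(\gamma)$. Let $\xi$ be least with $c_\gamma(\xi)\geq\beta$, so $\xi\in N\cap\theta$.

There is $\xi'\in M\cap[\xi,\theta)$. If $\theta\leq\lambda_n$, take $\xi'=\xi$. Otherwise take $\xi'=g_i(\theta)$, where $i$ is one of the unboundedly many indices above and is large enough that $\xi\in\Cl(Y_i\cup\rg(x))$. But now $c_\gamma(\xi')\in M\cap[\beta,\gamma)$, which contradicts the choice of $\gamma$.

So every $x\in D$ has range contained in $\Cl(Y\cup\lambda_n)$ for some $n$. There are only $\lambda$ such sequences. This contradiction proves the claim.

Fix $Y$ as in the claim. Any $\lambda$ members of $\prod R$ have an upper bound, and $|\prod R|\leq2^\lambda=\lambda^+$. So $\prod R$ has an increasing cofinal sequence $\langle f_\xi\rangle_{\xi<\lambda^+}$. For each $\xi$, choose $x_\xi\in D$ and a cofinal $b_\xi\sub R$ of ordertype $\om$, such that $\chi_{Y,x_\xi}\geq f_\xi$ on $b_\xi$. Since $|R|^\om<\lambda$, a single set $b$ equals $b_\xi$ for unboundedly many $\xi$. The map $\chi(x)=\chi_{Y,x}\rest b$ is as desired.
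\end{proof}

We use the following theorem of Shelah (see \cite[Chapter 24]{Jech} or \cite{AM}). A $<^*$-increasing sequence in ${}^\om\OR$ whose length has cofinality $>2^\om$ has an exact upper bound, and hence a $\leq^*$-least upper bound.

\begin{tm}\label{tm:union}
Let $D_\alpha\sub\baire$ have cardinality $\leq\lambda$ for each $\alpha<\lambda^+$, and suppose that $\{(\alpha,x)\mid x\in D_\alpha\}$ is definable. Then $D=\bigcup_{\alpha<\lambda^+}D_\alpha$ has cardinality $\leq\lambda$.
\end{tm}
\begin{proof}
Suppose not, and let $b,\chi$ be given by Lemma~\ref{lem:cofinal}. Regard $\prod b$ as a subset of $\baire$. Let $E_\alpha=\chi``\bigcup_{\beta<\alpha}D_\beta$. Let $G$ be the set of $g\in\prod b$ such that, for some $\alpha<\lambda^+$, $g$ is a least upper bound of $E_\alpha$ in $(\prod b,\leq^*)$. Then $G$ is definable. As the sets $E_\alpha$ increase with $\alpha$, the relation $\leq^*$ prewellorders $G$.

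Let $\langle f_\xi\rangle_{\xi<\lambda^+}$ be $<^*$-increasing and cofinal in $\prod b$. Each $E_\alpha$ has cardinality $\leq\lambda$ and so is bounded, while their union is cofinal. Hence for club many $\alpha$, the sets $E_\alpha$ and $\{f_\xi\mid\xi<\alpha\}$ are mutually cofinal.

If such an $\alpha$ has cofinality $(2^\om)^+$, then by Shelah's theorem, $E_\alpha$ has a least upper bound. This bound is $\leq^*f_\alpha$, so we may take it in $\prod b$. Therefore $G$ is cofinal in $\prod b$, and so $|G|>\lambda$. This contradicts Theorem~\ref{tm:cantor} and Lemma~\ref{lem:thin}.
\end{proof}

The following corollary gives parts~\ref{item:long} and~\ref{item:psp}, and completes the proof of Theorem~\ref{tm:main}. We use two facts from \cite[Chapters 5 and 7]{DMR}: projections of $\lambda$-Borel sets are $\lambda$-analytic, and $\lambda$-analytic sets have the $\lambda$-perfect set property.

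\begin{cor}
Under the assumptions of this subsection:
\begin{enumerate}
\item No wellorder of a set $D\sub\pow(\lambda)$ of cardinality $>\lambda$ is definable.
\item Every $\Sigma_1(\her_{\lambda^+})$ set $A\sub\pow(\lambda)$ has the $\lambda$-perfect set property.
\end{enumerate}
\end{cor}
\begin{proof}
Part 1: Given such a wellorder, let $D_\alpha$ consist of its first $\alpha$ elements, for $\alpha<\lambda^+$. This sequence contradicts Theorem~\ref{tm:union}.

Part 2: We may assume that $A=\{x\sub\lambda\mid\psi(x,u)\}$, where $\psi$ is $\Sigma_1$ and $u\sub\lambda$. For $\alpha\in[\lambda,\lambda^+)$, let $A_\alpha$ be the set of $x\sub\lambda$ for which there are:
\begin{enumerate}
\item[--] an extensional relation $E$ on $\lambda$, and a map $\rho:\lambda\to\alpha$ such that $a\mathrel{E}a'$ implies $\rho(a)<\rho(a')$,
\item[--] an injection $\pi:\lambda\to\lambda$ such that for each $\beta<\lambda$, the set of $E$-predecessors of $\pi(\beta)$ is $\pi``\beta$, and
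\item[--] points $a_x,a_u$, whose sets of $E$-predecessors are $\pi``x$ and $\pi``u$, such that $(\lambda,E)\models\psi(a_x,a_u)$.
\end{enumerate}
By the Mostowski collapse and $\Sigma_1$ absoluteness, $A=\bigcup_\alpha A_\alpha$. The sequence of these sets is definable.

After identifying $\alpha$ with a wellorder of $\lambda$, the listed requirements are first order conditions on relations over $\lambda$. So they define a $\lambda$-Borel set of tuples, and $A_\alpha$ is $\lambda$-analytic. If some $A_\alpha$ has cardinality $>\lambda$, then it contains a closed copy of $\pow(\lambda)$, and so does $A$. Otherwise $|A|\leq\lambda$, by Theorem~\ref{tm:union}.
\end{proof}

\section{Questions}\label{sec:questions}

\begin{enumerate}
\item Does MM imply that the axiom of choice fails in $L(\pow(\lambda))$? Our proof stops at level $\lambda^+$ because of the wellfoundedness hypothesis in Lemma~\ref{lem:sandwich}. The construction keeps a given wellorder of $\lambda$ wellfounded in the direct limit. We do not know how to do this for a prewellorder of $\baire$.
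\item Does MM give the full $\lambda$-perfect set property for all $\lambda$-projective sets? Is the assumption $\lambda<\aleph_\lambda$ needed in parts~\ref{item:long} and~\ref{item:psp} of Theorem~\ref{tm:main}?
\item Can MM be replaced in Theorem~\ref{tm:main} by the Proper Forcing Axiom, or by Rado's Conjecture?
\end{enumerate}

\end{document}
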